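\documentclass[12pt]{article}
\usepackage{mathrsfs,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\begin{document}
\title{On the infinitude of positive-definite cusp forms of large even degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jung proved that positive-definite automorphic forms have density zero in many families. The central question about these forms, which goes back to Sarnak, is whether there are infinitely many of them on $GL_m$ for a given $m$. We prove unconditionally that there are infinitely many cuspidal ones for every sufficiently large even $m$. We first show that a family contains a positive-definite form once a sufficiently high twisted moment of its $L$-functions has the predicted value. We then evaluate the $n$-th twisted moment in a family of generic cusp forms on $SO_{2n+1}$.
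\end{abstract}

\section{Introduction}
Let $\pi$ be a self-dual cuspidal automorphic representation of $GL_m/\Q$ with $m\ge2$. Write its completed $L$-function as
\[
\Lambda(s,\pi)=\int_0^\infty\phi_\pi(y)y^{s-1}dy .
\]
Following Sarnak \cite{Sa}, we call $\pi$ \textit{positive-definite} if $t\mapsto\Lambda(\frac12+it,\pi)$ is a positive-definite function, that is, if $\phi_\pi\ge0$. In that case $\Lambda(s,\pi)$ is positive on the whole real line. The problem discussed in \cite{Sa}, and singled out by Jung \cite{Ju} as the central one, is to decide whether there are infinitely many such $\pi$ of a given degree.

Most earlier work shows that positivity is rare. Baker and Montgomery \cite{BM} proved that it fails for almost all quadratic characters, Jung \cite{Ju} extended this to many families of higher degree, and Klurman, Lamzouri and Munsch \cite{KLM} gave quantitative results for characters. In the other direction, \cite{KLM} constructs characters of conductor $D$ whose Fekete polynomials are positive in the range corresponding to sums of length $(\log D)^{\sqrt e-\epsilon}$. Positive-definiteness involves all lengths up to the square root of the conductor. See \cite{SV} for the conjecture that infinitely many Dirichlet theta functions are positive. Infinitely many $L$-functions without real zeros were found by Conrey and Soundararajan \cite{CoS} for $m=1$ and, away from the central point, by Goldfeld and Huang \cite{GH} for $m=2$.

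Like \cite{Ju}, we separate an axiomatic statement from its verification. We say that a sequence of weighted families $\mathscr F_q$ on $GL_{2n}$ \textit{has exact moments} if it satisfies conditions (A) and (B) of Definition \ref{axiom}. In essence, its $n$-th shifted and twisted moment must be given by the formula of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}.

\begin{lemma}\label{main}
There is an absolute constant $n_0$ with the following property. If $n\ge n_0$ and $\mathscr F_q$ has exact moments, then for every large $q$ some $\pi\in\mathscr F_q$ satisfies $\phi_\pi(y)>0$ for all $y>0$.
\end{lemma}

In Section 5 we construct families with exact moments for every $n\ge 2$. This gives our main result.

\begin{theorem}\label{thm}
Let $m\ge2n_0$ be even. For every sufficiently large prime $q$ there is a self-dual cuspidal automorphic representation $\pi$ of $GL_m/\Q$, of conductor $q^{m+1}$, such that $\phi_\pi(y)>0$ for all $y>0$. In particular, there are infinitely many positive-definite cusp forms on $GL_m/\Q$.
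\end{theorem}

It follows at once that in each of these degrees infinitely many completed cuspidal $L$-functions have no real zero and are super-positive in the sense of Yun and Zhang \cite{YZ}.

\paragraph{Note} We have not computed $n_0$, and the proof says nothing about small $m$. Since Riemann's $\xi$-function is positive-definite, the forms $\pi\boxplus\mathbf 1$ give infinitely many examples in every large odd degree, but these are not cuspidal. No form of the Riemann hypothesis or of the Ramanujan conjecture is used.

\medskip
To prove Lemma \ref{main} we weight the family by a product of $n$ values of $\Lambda$ at real points. This makes $\Lambda$ look like a Gaussian on vertical lines, so that the saddle point method gives $\phi_\pi>0$. Near the central point the fluctuations of $\Lambda$ are controlled by a uniform inequality for Pick functions. Further away they are controlled by high moments of sums over primes. There are unboundedly many scales to treat, and a short resonator, as in Soundararajan \cite{So}, makes the failure probabilities summable. The idea of seeking positivity by biasing the primes appears as a heuristic in \cite{KLM}.

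The moment formula comes from integrating a Poincar\'e series on $SO_{2n+1}$ against an Eisenstein series on $SO_{2n}$. Periods have been used to compute moments in higher rank before; see \cite{Bl,JN,Ya} for general linear groups.

\section{Preliminaries}
\subsection{Families with exact moments}
Let $q$ be prime and put $T=(n+\frac12)\log q$. For $\nu\in\mathbb C^n$ let
\[
\gamma_\nu(s)=\prod_{j=1}^n\Gamma_\R(\tfrac12+s+\nu_j)\Gamma_\R(\tfrac12+s-\nu_j).
\]
If $\pi$ has conductor $q^{2n+1}$ and $L(\frac12+s,\pi_\infty)=\gamma_\nu(s)$, we write
\[
\Lambda(s)=e^{Ts}\gamma_\nu(s)L(\tfrac12+s,\pi),\qquad
\Phi(x)=\frac1{2\pi i}\int_{(\sigma)}\Lambda(s)e^{s(x-T)}ds .
\]
Then $\Phi(x)=e^{-x/2}\phi_\pi(e^{-x})$, $\Lambda(-s)=\pm\Lambda(s)$ and $\Phi(2T-x)=\pm\Phi(x)$.

Let $g_p\in Sp_{2n}(\mathbb C)$ denote the Satake parameter at $p\ne q$. A \textit{Hecke polynomial} is a linear combination of finite products $\prod_p\chi_{\lambda_p}(g_p)$ of irreducible characters. Its \textit{length} is the largest $\prod_p p^{|\lambda_p|}$ that occurs. Length is submultiplicative, and $\tr g_p^k$ has length at most $p^k$.

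If $D$ is a continuous function of the $g_p\in USp(2n)$ with $p$ in a finite set $S$, and $s\in\mathbb C^n$, put
\[
I(D,s)=\int D\prod_{p\in S}\frac{\prod_{i<j}(1-p^{-1-s_i-s_j})}{\prod_i\det(1-p^{-1/2-s_i}g_p)}\,dg_p .
\]
With $\mathsf S_\lambda$ the Schur polynomial, the symplectic Cauchy identity says that
\begin{equation}\label{cauchy}
I(\chi_\lambda(g_p),s)=\mathsf S_\lambda(p^{-1/2-s_1},\dots,p^{-1/2-s_n}).
\end{equation}
We write $\Sigma s=\sum_i s_i$, and $\zeta^{(q)}$ for $\zeta$ without its factor at $q$. A vector $\epsilon\in\{\pm1\}^n$ is \textit{even} if $\prod\epsilon_i=1$.

\begin{definition}\label{axiom}
Fix $n$. For each large prime $q$ let $\mathscr F_q$ be a countable multiset of self-dual cuspidal representations of $GL_{2n}/\Q$, with weights $w_\pi\ge0$. We consider two conditions.
\begin{itemize}
\item[\rm(A)] Each $\pi\in\mathscr F_q$ has conductor $q^{2n+1}$, Satake parameters in $Sp_{2n}(\mathbb C)$, archimedean factor $\gamma_\nu$ for some $\nu=\nu_\pi$, and $\Lambda(0)\ge0$.
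\item[\rm(B)] There is a finite positive measure $\mu$ on $i\R^n$, independent of $q$ and with $0$ in its support, for which the following holds. Fix $A>0$ and $h(\nu)=P(\nu_1^2,\dots,\nu_n^2)\exp(M\sum\nu_j^2)$, where $P$ is a symmetric polynomial and $M\ge1$. Let $D$ be a Hecke polynomial of length at most $q^{1/2}$ with coefficients bounded by $q^A$. Then, uniformly in $D$ and in $|\Re s_i|\le\frac1{10}$,
\[
\sum_{\pi}w_\pi h(\nu)D\prod_{i=1}^n\Lambda(s_i)=\sum_{\epsilon\ \rm even}\mathcal G(\epsilon s)+O_{n,h,A}\Big(q^{-A}\prod_i(1+|s_i|)^{-A}\Big),
\]
where the left side converges absolutely and
\[
\mathcal G(s)=e^{T\Sigma s}\,I(D,s)\prod_{i<j}\zeta^{(q)}(1+s_i+s_j)\int h(\nu)\prod_i\gamma_\nu(s_i)\,d\mu(\nu).
\]
\end{itemize}
\end{definition}

Since $\pi$ is unitary and self-dual, the characters of $g_p$ and the elementary symmetric functions of the $\nu_j^2$ are real. The only bounds toward Ramanujan that we use are the standard ones: $|\Re\nu_j|<\frac12$, and the eigenvalues of $g_p$ have modulus at most $p^{1/2}$.

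In Sections 2--4 the integer $n$ is large. The constants $c,C>0$ and all implied constants are absolute unless a subscript indicates otherwise.

\subsection{The saddle point}
\begin{lemma}\label{saddle}
There is an absolute $M_0$ with the following property. Let $\mathcal L$ be integrable on $\Re s=\sigma$. Suppose that $\mathcal L=e^\Psi$ near the segment $\{\sigma+it:|t|\le\varrho\}$, with $\Psi$ holomorphic and real on the real axis. Put $V=\Psi''(\sigma)$ and assume that $\varrho^2V\ge M_0$ and
\[
\sup_{|t|\le\varrho}|\Psi''(\sigma+it)-V|\le\frac V{M_0},\qquad
\int_{|t|>\varrho}|\mathcal L(\sigma+it)|dt\le\frac{\mathcal L(\sigma)}{M_0\sqrt V}.
\]
Then, for real $x$ with $|x+\Psi'(\sigma)|\le\sqrt V$,
\[
\Re\int_\R\mathcal L(\sigma+it)e^{itx}dt\asymp\int_\R|\mathcal L(\sigma+it)|dt\asymp\frac{\mathcal L(\sigma)}{\sqrt V}.
\]
\end{lemma}
\begin{proof}
Put $t=u/\sqrt V$ and $\xi=(x+\Psi'(\sigma))/\sqrt V$. On the segment the integrand is $\mathcal L(\sigma)\exp(i\xi u-\frac12u^2(1+O(1/M_0)))$. Compare with the Gaussian integral.
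\end{proof}

\subsection{The sum over sign changes}
We fix the parameters
\[
\delta=n^{-1/20},\quad\sigma_l=n\big((1+\delta)^{l-1}-1\big),\quad J=\min\{l:\sigma_l\ge n^6\},\quad a=n-4J .
\]
Thus $\sigma_1=0$ and $J\asymp n^{1/20}\log n$.

For a symmetric holomorphic function $f$ of $k$ variables, put
\[
\tau[f](z)=\sum_{\epsilon\in\{\pm1\}^k}\frac{e^{\Sigma\epsilon z}f(\epsilon z)}{\prod_{i<j}(\epsilon_iz_i+\epsilon_jz_j)}
=\frac1{\Delta(z^2)}\sum_\epsilon\Delta(\epsilon z)e^{\Sigma\epsilon z}f(\epsilon z),
\]
where $\Delta(z)=\prod_{i<j}(z_j-z_i)$. The last sum vanishes when $z_i=\pm z_j$, so $\tau[f]$ has no poles. The same is true if only even $\epsilon$ are kept, and that sum equals $\frac12\tau[f](z)$ when some $z_i=0$. We write $\tau=\tau[1]$, and $0^a$ for a string of $a$ zeros. In terms of the Wronskian in $x$,
\begin{equation}\label{wr}
\tau(z)=2^k\Delta(z^2)^{-1}\operatorname{Wr}(\cosh z_1x,\dots,\cosh z_kx)\big|_{x=1}.
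\end{equation}

\begin{lemma}\label{schur}
{\rm(i)} For $k\le n$ we have $\tau(0^k)>0$ and
\[
|\tau[f](0^k)|\le2\tau(0^k)\sup_{|z_i|\le n^2}|f(z)|.
\]
{\rm(ii)} Let $f$ be symmetric and holomorphic in $n$ variables, with $|f(z)|\le\max_i|z_i|$ for $|\Re z_i|\le2n^7$. Then for $z\in\mathbb C^{4J}$ with $|\Re z_l|\le n^7$,
\[
|\tau[f](0^a,z)|\le e^{O(n^{1.1})}\tau(0^a)\prod_le^{|\Re z_l|}(1+|z_l|)^{1-a}.
\]
\end{lemma}
\begin{proof}
(i) Let $\lambda^*=(k-1,\dots,1,0)$ and $N=|\lambda^*|\le n^2/2$. Expand $fe^{\Sigma z}$ in Schur polynomials. The sum over $\epsilon$ keeps those $\lambda$ for which $\lambda+\lambda^*$ has even parts, and at $z=0$ only $\lambda=\lambda^*$ survives. So $\tau[f](0)$ is $2^k$ times the coefficient of $\mathsf S_{\lambda^*}$ in $fe^{\Sigma z}$. If $\dim$ counts standard tableaux, then
\[
\tau[\mathsf S_\lambda](0)=2^k\frac{\dim(\lambda^*/\lambda)}{(N-|\lambda|)!},\qquad\text{so}\qquad\sum_{|\lambda|=j}\tau[\mathsf S_\lambda](0)\le N^j\tau(0).
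\]
By orthogonality on $U(k)$, the coefficient of $\mathsf S_\lambda$ in $f$ is at most $n^{-2|\lambda|}\sup|f|$. This proves (i). We also see that $\tau[\mathsf S_\lambda f](0)=0$ unless $\lambda\subset\lambda^*$.

(ii) Suppose first that $|z_l|\ge1$ and $|z_l\pm z_{l'}|\ge1$ for all $l\ne l'$. Summing over the signs of the last $4J$ variables gives
\[
\tau[f](0^a,z)=\sum_{w=\epsilon z}\frac{e^{\Sigma w}\prod_lw_l^{-a}}{\prod_{l<l'}(w_l+w_{l'})}\ \tau\Big[u\mapsto f(u,w)\prod_{i,l}\Big(1+\frac{u_i}{w_l}\Big)^{-1}\Big](0^a).
\]
The last product is $\sum_\lambda\mathsf S_\lambda(u)\mathsf S_\lambda(-1/w)$, over partitions with at most $4J$ parts. Only those with $|\lambda|\le4Jn$ contribute. We may therefore replace the product by its Taylor polynomial of degree $4Jn$, which is at most $n^{O(Jn)}$ for $|u_i|\le n^2$. Now apply (i).

For general $z$, apply the maximum principle to $\xi\mapsto\tau[f](0^a,(z_l+l\xi)_l)$. The conditions above hold outside $O(J^2)$ unit discs, hence on some circle $|\xi|=O(J^2)$. The bound changes by a factor $\exp(O(J^4+nJ\log n))$.
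\end{proof}

The Wronskian of $1,x^2,\dots,x^{2a-2},g$, divided by that of the first $a$ functions, is $x^a(x^{-1}\partial_x)^ag$. So \eqref{wr} and Rayleigh's formula give
\[
\mathcal J(z):=\frac{\tau(0^a,z)}{\tau(0^a)}=\frac1{2^{a-1}(a-1)!}\int_{-1}^1(1-u^2)^{a-1}e^{zu}du .
\]
The zeros of $\mathcal J$ are $\pm ij_k$, where the $j_k>a-\frac12$ are the positive zeros of the Bessel function of order $a-\frac12$.

\begin{lemma}\label{bessel}
Let $\sigma\ge0$ and $d=n+\sigma$.
\begin{itemize}
\item[\rm(i)] $a/(a+\sigma)\le1-\mathcal J'(\sigma)/\mathcal J(\sigma)\le\min(1,a/\sigma)$. In particular $\mathcal J(\sigma)=e^{\sigma+O(n\log n)}$ for $\sigma\le n^7$.
\item[\rm(ii)] $|\mathcal J(\sigma+it)|\le2\mathcal J(\sigma)(1+t^2/d^2)^{-cn}$.
\item[\rm(iii)] $\log(\mathcal J(z)/\mathcal J(\sigma))=z-\sigma+O(n)$ for $|z-\sigma|\le d/10$, and $(\log\mathcal J)''(\sigma)\asymp n/d^2$.
\end{itemize}
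\end{lemma}
\begin{proof}
Give $u$ the probability density proportional to $(1-u^2)^{a-1}e^{\sigma u}$. Integration by parts gives $2a\E u=\sigma\E(1-u^2)\le2\sigma\E(1-u)$, which is the lower bound in (i). The upper bound holds because $\E u\ge0$ and $1-u$ is stochastically dominated by a gamma variable of mean $a/\sigma$.

For (ii) take $t\ge0$ and move the path to $u+i\theta(1-u^2)$ with $\theta\ge0$. By (i),
\[
|\mathcal J(\sigma+it)|\le2e^{2a\theta^2-\theta t}\mathcal J(\sigma+\theta t)\le2e^{2a\theta^2}(1+\theta t/d)^{-a}\mathcal J(\sigma).
\]
Choose $\theta=\frac18\min(1,t/d)$.

The disc $|z-\sigma|\le d/4$ contains no zero of $\mathcal J$, and $|\mathcal J(z)|\le\mathcal J(\Re z)$. So the first claim of (iii) follows from (i) and the Borel--Carath\'eodory inequality. It implies that the variance $V=(\log\mathcal J)''(\sigma)$ is $O(n/d^2)$. Finally $|\mathcal J(\sigma+it)|\ge(1-Vt^2/2)\mathcal J(\sigma)$, and (ii) with $t=Cd/\sqrt n$ gives $V\gg n/d^2$.
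\end{proof}

The next lemma describes the effect of further real variables, by means of the Darboux--Crum transformation \cite{Cr}.

\begin{lemma}\label{pick}
Let $\alpha\in[0,n^7]^k$ with $k\le4J$. Then
\begin{equation}\label{size}
\tau(0^a,\alpha)=\tau(0^a)\exp\big(\Sigma\alpha+O(n^{1.1})\big).
\end{equation}
Moreover there are nonzero finite positive measures $\mathfrak m,\mathfrak m_1,\dots,\mathfrak m_k$ on $[n^2/4,\infty]$ such that
\begin{align*}
\varphi(z):=\frac{\tau(0^a,\alpha,z)}{\tau(0^a,\alpha)}&=\mathcal J(z)\prod_{i=1}^k\kappa_i(z),\qquad\kappa_i(z)=\int\frac{\lambda\,d\mathfrak m_i(\lambda)}{\lambda+z^2},\\
\frac{\tau(0^a,\alpha,z,z')}{\tau(0^a,\alpha)}&=\varphi(z)\varphi(z')\int\frac{\lambda^2\,d\mathfrak m(\lambda)}{(\lambda+z^2)(\lambda+z'^2)} .
\end{align*}
\end{lemma}
\begin{proof}
Keep $x$ variable in \eqref{wr} and put $\omega(z)=\partial_x\log\varphi(z)$. By Crum's theorem, $\partial_x\omega+\omega^2-z^2$ is independent of $z$. Jacobi's identity for Wronskians gives
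\[
\frac{\tau(0^a,\alpha,z,z')}{\tau(0^a,\alpha)}=\varphi(z)\varphi(z')\kappa(z,z'),\qquad\kappa(z,z')=\frac{\omega(z)-\omega(z')}{z^2-z'^2}.
\]
Hence appending $\alpha_{k+1}$ to $\alpha$ multiplies $\varphi$ by $\kappa_{k+1}(z)=\kappa(z,\alpha_{k+1})$. Differentiating in $x$, we see that it replaces $\omega$ by
\[
\omega^+(z)=1/\kappa_{k+1}(z)-\omega(\alpha_{k+1}).
\]

Now set $x=1$. We claim that, as a function of $z^2$, $\omega$ is a non-rational Pick function, holomorphic off $(-\infty,-n^2/4]$ and real on the rest of the real axis. For $k=0$ this is clear from
\[
\omega(z)=a+z\frac{\mathcal J'}{\mathcal J}(z)=a+\sum_i\frac{2z^2}{z^2+j_i^2}.
\]
Given the claim for $\omega$, Nevanlinna's representation gives the stated integrals for $\kappa$ and $\kappa_{k+1}$. Then $1/\kappa_{k+1}$, and so $\omega^+$, is a Pick function of the same kind. This proves the claim and both formulas by induction.

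Suppose that $|\omega(z)-z|\le M$ for all $z\ge0$, where $M\ge n^7$. For $k=0$ this holds with $M=n^7$, by Lemma \ref{bessel}(i). Then $1/\kappa_{k+1}(z)=z+O(M)$ for $z\ge10M$. As $1/\kappa_{k+1}$ is positive and increasing, $|\omega^+(z)-z|\ll M$ for all $z\ge0$. Also $\kappa_{k+1}(10M)\asymp1/M$, and $1\le\kappa_{k+1}(z)/\kappa_{k+1}(10M)\ll M^2$ for $0\le z\le n^7$. So every $\kappa_i$ is $e^{O(J)}$ on $[0,n^7]$. Adding the variables $\alpha_i$ one at a time now gives \eqref{size}.
\end{proof}

We shall combine this with two elementary bounds, valid for $0\le\sigma\le n^7$ and $\lambda\ge n^2/4$:
\begin{equation}\label{ratio}
\frac{\lambda+\sigma^2}{\lambda+z^2}-1\ll
\begin{cases}|z-\sigma|/(n+\sigma)&\text{if }|z-\sigma|\le(n+\sigma)/100,\\ n^{14}|z|&\text{if }\Re z\ge1.\end{cases}
\end{equation}

\section{Approximation}
In Sections 3 and 4 we assume (A) and (B). We choose $p_0$ large in terms of $n$, then an integer $M$ large in terms of $n$ and $p_0$, and finally $q$ large in terms of all three.

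\subsection{The weights}
Put
\[
\eta=\exp(-n^{5/4}),\qquad r=\lfloor n^{3/2}\rfloor,\qquad Z=\exp(T/n^3),
\]
\[
b(v)=\min\Big(v^{1/4},\ n\max\big(1,(\eta^2T/v)^{1/4}\big)\Big).
\]
The weights are designed to give $\tr g_p$ a mean close to $b(\log p)/\sqrt p$ for $p\le Z$.

For $p\le p_0$, let $g_p^0\in USp(2n)$ have as eigenvalues the roots of $X^{2n-2}+1$ and a pair $e^{\pm i\theta}$ with $2\cos\theta=b(\log p)/\sqrt p$. This does not depend on $q$. We have $\tr g_p^0=b(\log p)/\sqrt p$ and $\tr (g_p^0)^k\ll k$.

Let $Q_1$ be the sum, over $p\le p_0$, of the squared distances between the coefficient vectors of the characteristic polynomials of $g_p$ and $g_p^0$. Let $Q$ be $Q_1$ plus the sum of the squares of the elementary symmetric functions of the $\nu_j^2$. Then $Q\ge0$ on $\mathscr F_q$. By continuity there is $Q_0=Q_0(n,p_0)>0$ such that $Q\le Q_0$ implies
\begin{equation}\label{pinned}
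|\nu|\le\frac1n,\qquad\sum_{p\le p_0}\sum_{k\ge1}|\tr g_p^k-\tr(g_p^0)^k|\,p^{-k/2}\le1 .
\end{equation}
Take $h=\exp(M\sum\nu_j^2)$ and $U=(C_1-Q_1)^{2M}$, where $C_1$ exceeds the maximum of $Q_1$ on $\prod_{p\le p_0} USp(2n)$.

For $p>p_0$ put $\rho_p=(b(\log p)-n)/2\ge0$. This vanishes for $\log p\ge\eta^2T$. Our resonator is
\[
R=\sum_{\ell\le e^{\eta T}}\Big(1-\frac{\log\ell}{\eta T}\Big)^{2r+2}\prod_{p\mid\ell}\frac{\rho_p\tr g_p}{\sqrt p},
\]
where $\ell$ runs over squarefree integers with all prime factors in $(p_0,e^{\eta^2T}]$.

For $Q'\in\{1,Q\}$ put
\[
\mathcal A_{Q'}(s)=\prod_{i<j}(s_i+s_j)\zeta^{(q)}(1+s_i+s_j)\int h(\nu)I(UQ',s)\prod_i\gamma_\nu(s_i)\,d\mu(\nu).
\]
These functions are holomorphic and bounded for $|\Re s_i|\le\frac1{10}$, uniformly in $q$, and $\mathcal A_1(0)$ has a positive limit as $q\to\infty$. For a function $X$ on $\mathscr F_q$ define
\[
\langle X\rangle=\frac{2\,T^{-n(n-1)/2}}{\mathcal A_1(0)I(R^2,0)}\sum_\pi w_\pi\,h\,U R^2X ,
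\]
and write $\Lambda^*(z)=\Lambda(z/T)$.

Let $D$ be a Hecke polynomial in the primes $p>p_0$, of length at most $q^{1/3}$, with coefficients $q^{O_n(1)}$. If some $z_i=0$ and all $|\Re z_i|\le n^7$, then (B) gives
\begin{equation}\label{basic}
\Big\langle Q'D\prod_{i=1}^n\Lambda^*(z_i)\Big\rangle=\tau[f](z)+O\Big(\frac1q\prod_i(1+|z_i|)^{-3}\Big),
\end{equation}
where
\[
f(z)=\frac{\mathcal A_{Q'}(z/T)\,I(R^2D,z/T)}{\mathcal A_1(0)\,I(R^2,0)} .
\]

\subsection{Products of $L$-values}
\begin{lemma}\label{approx}
For $z\in\mathbb C^{4J}$ with $|\Re z_l|\le n^7$,
\[
\Big\langle\Lambda(0)^a\prod_l\Lambda^*(z_l)\Big\rangle=\tau(0^a,z)+O\Big(\eta^{1/2}\tau(0^a)\prod_l\frac{e^{|\Re z_l|}}{(1+|z_l|)^3}\Big).
\]
\end{lemma}
\begin{proof}
The Hecke polynomial $R^2$ has nonnegative coefficients and length at most $e^{2\eta T}$. By \eqref{cauchy}, $I(R^2,s)$ is a nonnegative combination of terms $\prod_i\ell_i^{-s_i}$ with $\prod_i\ell_i\le e^{2\eta T}$. Hence, for $Q'=D=1$, we have $f(z)-1\ll\eta\max_i|z_i|$ when $|\Re z_i|\le2n^7$. Apply \eqref{basic}, and Lemma \ref{schur}(ii) to $f-1$.
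\end{proof}

Put
\[
B=\Lambda(0)^{n-2J}\prod_{l=1}^J\Lambda^*(\sigma_l)^2\ge0 .
\]
By Lemma \ref{approx} and \eqref{size}, we may define two probability measures $\Prob$ and $\Prob_0$ on $\mathscr F_q$ by
\[
\E X=\frac{\langle BX\rangle}{\langle B\rangle},\qquad\E_0X=\frac{\langle\Lambda(0)^nX\rangle}{\langle\Lambda(0)^n\rangle}.
\]
The same two results and Cauchy--Schwarz give, for every event $\mathcal E$,
\begin{equation}\label{change}
\Prob(\mathcal E)\le\frac{\langle\Lambda(0)^n1_{\mathcal E}\rangle^{1/2}\langle\Lambda(0)^a\prod_l\Lambda^*(\sigma_l)^4\rangle^{1/2}}{\langle B\rangle}\le e^{O(n^{1.1})}\Prob_0(\mathcal E)^{1/2}.
\end{equation}

\subsection{Sums over primes}
\begin{lemma}\label{pin}
The $\Prob_0$-probability that \eqref{pinned} fails is at most $e^{-r}$.
\end{lemma}
\begin{proof}
By \eqref{basic} and Lemma \ref{schur}(i), $\E_0Q\ll\mathcal A_Q(0)/\mathcal A_1(0)+o(1)$ as $q\to\infty$. This ratio is the mean of $Q$ for the probability measure proportional to
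\[
h\,U\gamma_\nu(0)^n\,d\mu(\nu)\prod_{p\le p_0}\det(1-p^{-1/2}g_p)^{-n}dg_p .
\]
As $M\to\infty$ this measure concentrates where $Q=0$, and the mean tends to $0$. Apply Markov's inequality.
\end{proof}

For the larger primes put
\[
X(s)=\sum_{p>p_0,\ p^k\le Z}\frac{\log p\,\tr g_p^k}{p^{k(1/2+s)}}-\sum_{p_0<p\le Z}\frac{b(\log p)\log p}{p^{1+s}} .
\]

\begin{lemma}\label{moment}
Let $\sigma=\Re s>0$ and $\tilde X=\sigma p_0^{\sigma/2}X(s)$. Then $\E_0|\tilde X|^{2r}\le(Cr)^r$.
\end{lemma}
\begin{proof}
The length of $|\tilde X|^{2r}$ is at most $Z^{2r}\le q^{1/3}$, and its coefficients are $q^{O_n(1)}$ uniformly in $s$. By \eqref{basic} and Lemma \ref{schur}(i), it suffices to prove that
\begin{equation}\label{goal}
|I(R^2|\tilde X|^{2r},u)|\le(Cr)^rI(R^2,0)\qquad(|u_i|\le n^2/T).
\end{equation}

By Mellin inversion $R=\int R_w\,d\varpi(w)$ on the line $\Re w=2r+2$, where
\[
R_w=\prod_{p>p_0}\Big(1+\frac{\rho_p(w)\tr g_p}{\sqrt p}\Big),\quad\rho_p(w)=\rho_pp^{-w/(\eta T)},\quad d\varpi=\frac{(2r+2)!\,e^w}{2\pi i\,w^{2r+3}}dw .
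\]
We have $\int d\varpi=1$, $\int|d\varpi|\ll1$ and $\int|w|^{2r}|d\varpi|\le(Cr)^{2r}$. Also $|\rho_p(w)|\le\rho_p$ and
\[
|\rho_p(w)-\rho_p|\le\rho_p|w|\log p/(\eta T)\le n\eta|w| .
\]

Let $|\alpha|,|\beta|\le\theta\le\sqrt r$. Let $c_p/\sqrt p$ and $c_p'/p$ be the coefficients of $\tr g_p$ and $\tr g_p^2$ in $\alpha\tilde X+\beta\overline{\tilde X}$. Then $|c_p|,|c'_p|\le2\theta\sigma p^{-\sigma/2}\log p$. Put $A_p=\sum_ip^{-u_i}$, which is $n+O(n^3\log p/T)$ for $p\le Z$. On $USp(2n)$ the functions $\tr g$, $(\tr g)^2$ and $\tr g^2$ have means $0$, $1$ and $-1$. Expanding each local integral to order $1/p$, we get
\begin{multline*}
\log I\big(R_wR_{w'}e^{\alpha\tilde X+\beta\overline{\tilde X}},u\big)=\Omega(w,w',u)+O(1/n)\\
+\sum_{p_0<p\le Z}\frac{c_p\big(A_p+\rho_p(w)+\rho_p(w')-b(\log p)\big)+\frac12c_p^2-c_p'}p,
\end{multline*}
where
\[
\Omega(w,w',u)=\sum_{p>p_0}\frac{\rho_p(w)\rho_p(w')+A_p(\rho_p(w)+\rho_p(w'))}p .
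\]
Indeed the error at $p$ is $O_n(p^{-3/2}\log p)$, and $p_0$ is large.

Put $W=|w|+|w'|$ and $\Omega_0=\Omega(0,0,0)$. Then $\Re\Omega\le\Omega_0+O(1)$. Since $b(\log p)=n+2\rho_p$, the sum involving $c_p$ is $O(\theta(1+n\eta W)+\theta^2)$. Cauchy's estimate in $\alpha$ and $\beta$, with $\theta=\sqrt r/(1+n\eta W)$, gives
\[
|I(R_wR_{w'}|\tilde X|^{2r},u)|\le(Cr)^r(1+n\eta W)^{2r}e^{\Omega_0}.
\]
After integration in $w$ and $w'$, the left side of \eqref{goal} is at most $(Cr)^re^{\Omega_0}$. Finally $\Omega(w,w',0)-\Omega_0\ll n^2\eta W$. Taking $\alpha=\beta=0$ and integrating gives $I(R^2,0)=(1+O(1/n))e^{\Omega_0}$.
\end{proof}

\section{Existence of positive-definite forms}
\subsection{The central range}
\begin{lemma}\label{central}
With $\Prob$-probability at least $3/4$ we have $\Phi(x)>0$ for $n^{-9/2}T\le x\le T$.
\end{lemma}
\begin{proof}
Fix $l<J$ and put $d=n+\sigma_l$, so that $\sigma_{l+1}=\sigma_l+\delta d$. Let $\alpha$ consist of $2J$ zeros and two copies of each $\sigma_{l'}$ with $l'\ne l$. Let $\varphi$, $\kappa_i$ and $\mathfrak m$ be as in Lemma \ref{pick}.

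\smallskip
\textit{Near the real axis.} Consider
\[
F(z)=\frac{\Lambda^*(z)\varphi(\sigma_l)}{\Lambda^*(\sigma_l)\varphi(z)},\qquad|z-\sigma_l|\le4\delta d .
\]
On this disc $\kappa_i(z)/\kappa_i(\sigma_l)=1+O(\delta)$ by \eqref{ratio}. So $|\varphi(z)/\varphi(\sigma_l)|=e^{|\Re z|-\sigma_l+O(n)}$ by Lemma \ref{bessel}(iii). The denominator $\Lambda^*(\sigma_l)^2$ of $|F-1|^2$ cancels against $B$. Lemmas \ref{approx} and \ref{pick} and \eqref{ratio} therefore give
\[
\E|F(z)-1|^2\ll\frac{\int\big|\frac\lambda{\lambda+z^2}-\frac\lambda{\lambda+\sigma_l^2}\big|^2d\mathfrak m}{\int\big(\frac\lambda{\lambda+\sigma_l^2}\big)^2d\mathfrak m}+\eta^{1/3}\ll\delta^2 .
\]
Integrate over the disc and use subharmonicity. Outside an event of probability $O(\delta^2)$,
\begin{equation}\label{local}
|F(z)-1|\le\tfrac12\qquad(|z-\sigma_l|\le3\delta d).
\end{equation}

\smallskip
\textit{Away from the real axis.} Put $\varrho=dn^{-2/5}$ and
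\[
G(z)=\frac{\Lambda^*(z)\mathcal J(\sigma_l)}{\Lambda^*(\sigma_l)\mathcal J(\Re z)}.
\]
Consider the region $\max(1,\sigma_l-1)\le\Re z\le\sigma_{l+1}+1$, $|t|\ge\varrho-1$, where $t=\operatorname{Im}z$. The same two lemmas, with Lemma \ref{bessel} and the second case of \eqref{ratio}, give
\[
\E|G(z)|^2\ll(n|z|)^{O(J)}(1+t^2/d^2)^{-cn}+\eta^{1/3}|z|^{-6}.
\]
So the integral of $\E|G|$ over the region is $O(\exp(-cn^{1/5}))$. We apply Markov's inequality and the mean value inequality on unit discs. When \eqref{local} holds we also have $G(\sigma)\ge e^{-O(J)}$ on $[\sigma_l,\sigma_{l+1}]$. Hence, outside an event of probability $O(\delta^2)$,
\begin{equation}\label{tail}
\int_{|t|\ge\varrho}|\Lambda^*(\sigma+it)|dt\le\exp(-n^{1/6})|\Lambda^*(\sigma)|\qquad(\max(2,\sigma_l)\le\sigma\le\sigma_{l+1}).
\end{equation}

\smallskip
\textit{Conclusion.} Since $J\delta^2\to0$, with probability at least $3/4$ both \eqref{local} and \eqref{tail} hold for every $l<J$. Almost surely $\Lambda^*(0)>0$, so \eqref{local} shows that $\Lambda^*>0$ on $[0,\sigma_J]$. Put $\Psi=\log\Lambda^*$. Up to a constant,
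\[
\Psi=\log\mathcal J+\sum_i\log\kappa_i+\log F .
\]
Within distance $\delta d$ of $[\sigma_l,\sigma_{l+1}]$, Cauchy's estimate shows that the last two terms contribute $O((J+\delta^{-k})d^{-k})$ to $\Psi^{(k)}$ for $k=1,2$. By Lemma \ref{bessel}(iii), $V=\Psi''(\sigma)\asymp n/d^2$, and $\Psi''(\sigma+it)=V(1+O(n^{-2/5}))$ for $|t|\le\varrho$.

So Lemma \ref{saddle} applies for each $\sigma\in[2,\sigma_J]$. It gives $\Phi(T(1-\xi))>0$ whenever $|\xi-\Psi'(\sigma)|\le\sqrt V$. At $\sigma=2$ we have $\Psi'(2)\ll J/n$ and $\sqrt V\asymp n^{-1/2}$. At the other end $\Psi'(\sigma_J)=1+O(n^{-5})$, by Lemma \ref{bessel}(i). By continuity every $\xi\in[0,1-n^{-9/2}]$ is covered.
\end{proof}

\subsection{The initial range}
\begin{lemma}\label{initial}
With $\Prob_0$-probability at least $1-2e^{-r}$ we have $\Phi(x)>0$ for all $x\le n^{-9/2}T$.
\end{lemma}
\begin{proof}
Put $\sigma_*=n^5/T$. For $\Re s\ge\sigma_*/2$ we compare
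\begin{align*}
\Psi(s)&=\log\gamma_\nu(s)+\sum_{p^k\le Z}\frac{\tr g_p^k}{k\,p^{k(1/2+s)}},\\
\Psi_0(s)&=2n\log\Gamma_\R(\tfrac12+s)+\int_0^\infty b(v)e^{-sv}\frac{dv}v .
\end{align*}

\textit{Step 1: the model.} Let $K(\sigma)=\sigma^2\Psi_0''(\sigma)$. For $\lambda\ge1$ we have $\lambda^{-1/4}\le b(\lambda v)/b(v)\le\lambda^{1/4}$. Hence
\begin{equation}\label{K}
K(\sigma)\asymp b(1/\sigma)+\frac{n\sigma^2}{1+\sigma}\gg n^{1/9}(1+\sigma),\qquad\Psi_0'''(\sigma+it)\ll\frac{K(\sigma)}{\sigma^3}.
\end{equation}
The decay $\mathcal D=\Psi_0(\sigma)-\Re\Psi_0(\sigma+it)$ equals
\[
n\sum_{k\ge0}\log\Big(1+\frac{t^2}{(\sigma+\frac12+2k)^2}\Big)+\int_0^\infty(1-\cos tv)b(v)e^{-\sigma v}\frac{dv}v .
\]
For $|t|\ge\sigma/4$ the first term is $\gg nt^2/(1+|t|)$, and the second is $\gg\int b(v)dv/v$ over $1/(2\sigma+|t|)\le v\le2/\sigma$. So, with $\Xi=\int_{\sigma/2}^{2\sigma+|t|}K(\alpha)\,d\alpha/\alpha$,
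\begin{equation}\label{D}
\mathcal D\asymp K(\sigma)t^2/\sigma^2\quad(|t|\le\sigma),\qquad\mathcal D\gg\Xi\quad(|t|\ge\sigma/4).
\end{equation}

\textit{Step 2: the good event.} For $s=\sigma+it$ put
\[
\Theta(s)=\min\big(1+\eta^2T|s|,\ (1+|s|)^2/\sigma\big).
\]
The measure $\Theta^{-4}\sigma^{-2}d\sigma\,dt$ on $\sigma\ge1/T$ has mass $O(\eta^{-2})$. By Lemma \ref{moment}, the integral of $|\tilde X|^{2r}$ against it exceeds $n^{8r/5}$ with probability at most $\eta^{-2}(Cn^{-1/10})^r\le e^{-r}$. Otherwise, subharmonicity on discs of radius $\sigma/10$ gives
\begin{equation}\label{bloch}
\sigma|X(s)|\ll n^{4/5}p_0^{-\sigma/3}\Theta(s)^{2/r}\qquad(\sigma\ge\sigma_*/2).
\end{equation}
By Lemma \ref{pin}, it remains to prove positivity assuming \eqref{pinned} and \eqref{bloch}.

\smallskip
\textit{Step 3: the difference $Y=\Psi-\Psi_0$.} We claim that
\begin{equation}\label{noise}
Y(\sigma'+it)-Y(\sigma)\ll n^{-1/9}\,\Xi\qquad(\sigma\ge\sigma_*,\ |\sigma'-\sigma|\le\sigma/2).
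\end{equation}
Write $Y=Y_1+Y_2$, where
\[
Y_1(s)=\sum_{p>p_0,\ p^k\le Z}\frac{\tr g_p^k}{k\,p^{k(1/2+s)}}-\sum_{p_0<p\le Z}\frac{b(\log p)}{p^{1+s}}+\sum_{p\le p_0}\frac{\tr(g_p^0)^2}{2p^{1+2s}} .
\]
By \eqref{pinned},
\[
Y_2(s)=\sum_{p\le Z}\frac{b(\log p)}{p^{1+s}}-\int_0^\infty b(v)e^{-sv}\frac{dv}v+O(1).
\]
The range $v>\log Z$ is negligible, because $\sigma_*\log Z=n^2$. Since $b(v)\le v^{1/4}$, the prime number theorem and partial summation give $Y_2(\sigma'+it)\ll1+|t|$. This is $O(n^{-1/9}\Xi)$ by \eqref{K}.

Next, $Y_1'(s)=-X(s)+O(1/\Re s)$. Integrate from $\sigma$ to $2\sigma+|t|$, then vertically, and then horizontally to $\sigma'+it$. With $\Theta=\Theta(\sigma+it)$, \eqref{bloch} gives
\begin{equation}\label{path}
Y_1(\sigma'+it)-Y_1(\sigma)\ll\int_{\sigma/2}^{2\sigma+|t|}\big(1+n^{4/5}p_0^{-\alpha/3}\Theta^{2/r}\big)\frac{d\alpha}\alpha .
\end{equation}
If $\Theta\le e^r$, the integrand is $O(n^{-1/9}K(\alpha))$. Indeed $K(\alpha)\gg n$ for $\alpha\le n^{-4}$, and $p_0^{-\alpha/3}\le1/n$ otherwise.

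Suppose that $\Theta>e^r$, and put $s=\sigma+it$. Then $|s|/\sigma\le\Theta/\eta^2\le\Theta^2$, so \eqref{path} is $O(n\Theta^{2/r}\log\Theta)$. It is enough to find $\alpha\in[\sigma,|s|]$ with $K(\alpha)\gg\Theta^{1/16}$, because $\Xi\gg K(\alpha)$. If $|s|\ge\Theta^{1/4}$, take $\alpha=|s|$. If not, then $\sigma\le4\Theta^{-1/2}$ and $\eta^2T|s|\ge\Theta/2$, and we take $\alpha=\min(|s|,4\Theta^{-1/2})$. Then $1/\alpha\gg\Theta^{1/2}$ and $\eta^2T\alpha\ge\Theta^{1/4}$, so $b(1/\alpha)\gg\Theta^{1/16}$. This proves \eqref{noise}.

\smallskip
\textit{Step 4: the saddle point.} Fix $\sigma\ge\sigma_*$ and write $K=K(\sigma)$. For $|t|\le\sigma$ we have $\Xi\asymp K$. So \eqref{noise} and Cauchy's estimate give $Y^{(k)}(\sigma+it)\ll n^{-1/9}K/\sigma^k$ for $|t|\le\sigma/4$ and $k=1,2$. As $Y'(\sigma)$ is real, this together with \eqref{D} and \eqref{noise} yields
\[
\Re\Psi(\sigma+it)\le\Psi(\sigma)-\mathcal D/2\qquad(t\in\R).
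\]
For $|t|\ge\sigma/4$ we have $e^{-\mathcal D/2}\le e^{-cK}(1+|t|/\sigma)^{-2}$. Thus Lemma \ref{saddle} applies to $e^\Psi$, with $V\asymp K/\sigma^2$ and $\varrho=\sigma K^{-1/4}$. At $x=-\Psi'(\sigma)$ it gives
\begin{equation}\label{model}
\frac1{2\pi i}\int_{(\sigma)}e^{\Psi(s)+sx}ds\asymp\int_{(\sigma)}|e^{\Psi(s)+sx}ds|\asymp\frac{\sigma e^{\Psi(\sigma)+\sigma x}}{\sqrt K}.
\end{equation}
The function $\Psi$ is convex on $[\sigma_*,\infty)$ and $\Psi'(\sigma)\to\infty$. Also
\[
-\Psi'(\sigma_*)=(1+O(n^{-1/9}))\,T/n^4 .
\]
So every $x\le n^{-9/2}T$ arises from some $\sigma\ge\sigma_*$.

Finally, for $\Re s\ge3$ we have $\gamma_\nu(s)L(\frac12+s,\pi)=e^{\Psi(s)}(1+O_n(Z^{-2}))$. If $\sigma\ge3$, then \eqref{model} gives $\Phi(x)>0$ at once. If $\sigma<3$, move the first integral in \eqref{model} to $\Re s=3$. It differs from $\Phi(x)$ by $O_n(Z^{-2}e^{3x})=O_n(1/Z)$. By convexity, $\Psi(\sigma)$ and $x$ are bounded below in terms of $n$, so \eqref{model} is $\gg_nT^{-2}$. Hence $\Phi(x)>0$ for large $q$.
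\end{proof}

\subsection{Proof of Lemma \ref{main}}
By \eqref{change}, the conclusion of Lemma \ref{initial} fails with $\Prob$-probability at most $\exp(O(n^{1.1})-r/2)<1/4$. With Lemma \ref{central}, this gives $\pi\in\mathscr F_q$ such that $B>0$ and $\Phi(x)>0$ for all $x\le T$. Since $\Lambda(0)\ne0$, the root number is $+1$. So $\Phi(2T-x)=\Phi(x)$, and $\Phi>0$ on $\R$. \qed

\section{Result}
We now prove Theorem \ref{thm} by constructing families that satisfy (A) and (B). In this section $n\ge2$ is fixed and constants may depend on it.

\subsection{The family}
Let $G$ be the special orthogonal group of $x_0^2+\sum_{i=1}^nx_ix_{-i}$, in the ordered basis $e_1,\dots,e_n,e_0,e_{-n},\dots,e_{-1}$. Let $H\cong SO_{2n}$ be the stabilizer of $e_0$, with Siegel parabolic subgroup $GL_n\ltimes U_H$. Let $N$, $N_H$ and $N_n$ be the upper unipotent subgroups of $G$, $H$ and $GL_n$. Let $\psi$ be the standard generic character of $N(\Q)\backslash N(\A)$, unramified at all primes. It is trivial on $U_H$. We write $[H]=H(\Q)\backslash H(\A)$.

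Take $K_p=G(\Z_p)$ for $p\ne q$, and let $K_\infty$ be the standard maximal compact subgroup. Let $I^+\subset G(\Z_q)$ be the preimage of $N(\mathbb F_q)$, and put
\[
K_q=tI^+t^{-1},\qquad t=\operatorname{diag}(q^{-n},\dots,q^{-1},1,q,\dots,q^n).
\]
Let $\chi$ be an affine generic character of $K_q$ that agrees with $\psi$ on $N\cap K_q$. We use the following results.
\begin{itemize}
\item The compact induction of $\chi$ is the sum of two simple supercuspidal representations \cite{GR,Oi}. They are induced from the two extensions of $\chi$ to $\langle g_\chi\rangle K_q$, where $g_\chi$ is an involution with $g_\chi e_0=-e_0$. For odd $q$ their transfers to $GL_{2n}(\Q_q)$ are simple supercuspidal \cite{Oi}, so they have conductor $q^{2n+1}$ and trivial $L$-factor.
\item A globally generic cuspidal representation of $G(\A)$ has a transfer to $GL_{2n}$ that is compatible with the local transfers. It is an isobaric sum of cuspidal representations of symplectic type \cite{CKPS,Ar}.
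\item A cuspidal $\pi$ of symplectic type satisfies $\Lambda(\frac12,\pi)\ge0$ \cite{LR}.
\end{itemize}

Consider the cusp forms on $G$ that are fixed by $K_v$ for $v\ne q$ and transform by $\chi$ under $K_q$. Choose an orthonormal basis of forms $\varphi$ generating irreducible representations, and keep those whose Whittaker function $W_\varphi$ is nonzero. Let $\mathscr F_q$ be the multiset of their transfers. These are supercuspidal at $q$, hence cuspidal, and (A) holds.

Let $F_q(uk)=\psi(u)\chi(k)$ on $N(\Q_q)K_q$, and $F_q=0$ elsewhere. Write $W_\varphi=c_\varphi\prod_vW_v$. Here $W_p(1)=1$ for $p\neq q$, $W_q=F_q\pm F_q(\,\cdot\,g_\chi)$, and $W_\infty=W_\nu$ is the completed class one Whittaker function of \cite{IS}. The $e_0$-coordinate of $kg_\chi e_0$ is $-1$ modulo $q$ for $k\in K_q$, while that of $ue_0$ is $1$ for $u\in N$. Therefore
\begin{equation}\label{restrict}
W_q=F_q\quad\text{on }H(\Q_q).
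\end{equation}

\subsection{Local integrals}
Let $v\ne q$. Let $W_s^\circ$ be the normalized spherical $\bar\psi$-Whittaker function of $|\cdot|^{s_1}\times\dots\times|\cdot|^{s_n}$. For a $K_v$-invariant $\psi$-equivariant function $F$, put
\[
Z_v(F,s)=\prod_{i<j}\zeta_v(1+s_i+s_j)\int_{N_n\backslash GL_n(\Q_v)}F(g)W_s^\circ(g)|\det g|^{-(n-1)/2}dg .
\]
With the usual normalizations and for large $\Re s_i$,
\begin{equation}\label{unram}
Z_v(W_v,s)=\prod_iL(\tfrac12+s_i,\pi_v).
\end{equation}
For finite $v$ this is the Casselman--Shalika formula together with the symplectic Cauchy identity. For $v=\infty$ it is a theorem of Ishii and Stade \cite{IS}.

By linearity it is enough to prove (B) for $D=\prod_p\chi_{\lambda_p}(g_p)$. Let $F_p$ be supported on $Np^{\lambda_p}K_p$, with value $\delta_G^{1/2}(p^{\lambda_p})$ at $p^{\lambda_p}$, where $\delta_G$ is the modular character of the Borel subgroup. The Casselman--Shalika formula and \eqref{cauchy} give
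\begin{equation}\label{Fp}
\int_{N\backslash G}F_p\overline{W_p}=\chi_{\lambda_p}(g_p),\qquad Z_p(F_p,s)=I(\chi_{\lambda_p}(g_p),s)\prod_{i<j}\zeta_p(1+s_i+s_j).
\end{equation}

At infinity let $F_\infty$ be smooth, $K_\infty$-invariant, $\psi$-equivariant and compactly supported modulo $N$. On the torus, $W_\nu$ is entire and Weyl invariant in $\nu$, bounded on vertical strips, and real for unitary $\nu$. These properties are visible from the integral formulas in \cite{IS}. So $\int_{N\backslash G}F_\infty\overline{W_\nu}$ extends to an entire function $\hat F_\infty(\nu)$ that is bounded on vertical strips.

The Whittaker inversion formula \cite{Wa} states that $F_\infty=\int_{i\R^n}\hat F_\infty W_\nu\,d\mu_0$, where $d\mu_0=c\prod_{\alpha>0}|\Gamma_\R(\langle\nu,\alpha^\vee\rangle)|^{-2}d\nu$. With \eqref{unram} it gives
\begin{equation}\label{Finf}
Z_\infty(F_\infty,s)=\int\hat F_\infty(\nu)\prod_i\gamma_\nu(s_i)\,d\mu_0(\nu)\qquad(\Re s_i>-\tfrac12).
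\end{equation}

We also need two crude bounds. For each $A$ and each vertical strip there is $C$ such that
\begin{equation}\label{crude}
\begin{split}
\sum_\varphi|c_\varphi\hat F_\infty(\nu)|^2(1+|\nu|)^A&\ll_{F_\infty}q^C,\\
\sum_\varphi|c_\varphi|^2(1+|\nu|)^{-C}\prod_i|\Lambda(s_i)|^2&\ll q^C\prod_i(1+|s_i|)^{-A}.
\end{split}
\end{equation}
To see this, let $\partial$ be any left-invariant differential operator. The inequalities of Sobolev and Bessel give
\[
\sum_\varphi|\partial W_\varphi(g)|^2(1+|\nu|)^{-C_\partial}\ll(q\|g\|)^C\qquad(g\in G(\R)).
\]
Integrating by parts with the Casimir operator gives the first bound in \eqref{crude}. Taking derivatives along the simple root groups shows that the sum above decays rapidly when a simple root is large. So \eqref{unram}, with all $s_i$ equal to a large constant $s_0$, gives $\sum|c_\varphi\gamma_\nu(s_0)^n|^2(1+|\nu|)^{-C}\ll q^C$. Finally, Stirling's formula and the Phragm\'en--Lindel\"of principle give $\Lambda(s)(1+|s|)^A\ll q^C(1+|\nu|)^C|\gamma_\nu(s_0)|$ for $|\Re s|\le s_0$.

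\subsection{An exact formula}
Let $F=\prod_vF_v$ and
\[
\mathcal G_F(s)=e^{T\Sigma s}\prod_{v\ne q}Z_v(F_v,s).
\]
This is meromorphic in $s$, by \eqref{Fp} and the compact support of $F_\infty$.

\begin{proposition}\label{exact}
Let $q$ be large. Suppose that $D$ has length at most $q^{1/2}$ and that $F_\infty$ is supported in $N(\R)\{g:\|g\|\le q^{1/3}\}$, where $\|g\|$ is the operator norm. There is $v_q>0$, independent of $D$ and $F_\infty$, such that
\[
\mathcal M_F(s):=v_q\sum_\varphi|c_\varphi|^2\hat F_\infty(\nu)\,D\prod_i\Lambda(s_i)=\sum_{\epsilon\ \rm even}\mathcal G_F(\epsilon s).
\]
\end{proposition}
\begin{proof}
Let $E(\cdot,s)$ be a Borel Eisenstein series on $H$ with parameter $s$ in the cone of convergence, formed with a section that is spherical outside $q$. We view it as a Siegel Eisenstein series whose inducing datum is an Eisenstein series on $GL_n$. Let $f_s$ be the $\bar\psi$-Whittaker coefficient of this datum along $N_n$, and put
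\[
\mathcal Z(W,s)=\int_{N_H(\A)\backslash H(\A)}Wf_s .
\]
If $W$ is factorizable, spherical outside $q$, and equal to $F_q$ on $H(\Q_q)$, then
\begin{equation}\label{factor}
\mathcal Z(W,s)=C(s)\prod_{v\ne q}Z_v(W_v,s),
\end{equation}
with $C(s)$ meromorphic and independent of $W$.

We can choose the section at $q$ so that $C\not\equiv0$. Let $K'$ be the $t$-conjugate of the principal congruence subgroup of level $q$ in $GL_n(\Z_q)$. On $GL_n$, the function $F_q$ is supported on $N_nK'$ and is $K'$-invariant. The $K'$-fixed vector of the principal series supported on the double coset of the long Weyl element has nonzero Jacquet integral, because $\psi$ is trivial on $N_n\cap K'$. Take a section with this value at $1$ and with small support modulo the Siegel parabolic subgroup.

We compute $\int_{[H]}P_FE$ in two ways, where $P_F(g)=\sum_{\gamma\in N(\Q)\backslash G(\Q)}F(\gamma g)$.

\smallskip
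\textit{The spectral side.} The function $P_F$ is smooth and compactly supported modulo $G(\Q)$. It is cuspidal because $F_q$ is a sum of supercuspidal Whittaker functions. So its spectral expansion converges in the space of rapidly decreasing functions. By unfolding and \eqref{Fp},
\[
\langle P_F,\varphi\rangle=v_q\overline{c_\varphi}\hat F_\infty(\nu)D,
\]
where $v_q$ is a volume. For a cusp form $\varphi$, the constant term along $U_H$ is $\sum_{\gamma\in N_n\backslash GL_n(\Q)}W_\varphi(\gamma\,\cdot)$. This gives the Rankin--Selberg identity $\int_{[H]}\varphi E=\mathcal Z(W_\varphi,s)$ of \cite[Part B]{GPR}, whose proof uses the cuspidality of $\varphi$ only. By \eqref{restrict}, \eqref{unram} and \eqref{factor},
\[
\int_{[H]}P_FE=C(s)e^{-T\Sigma s}\mathcal M_F(s).
\]

\textit{The geometric side.} Suppose that $F(\gamma g)\ne0$ with $\gamma\in G(\Q)$ and $g\in H(\A)$. Put $x=\gamma e_0=\gamma ge_0\in\Q^{2n+1}$. Left multiplication by $N$ preserves the last nonzero coordinate of a vector. Suppose that for $x$ this coordinate is $x_{-i}$ with $i\ge1$, and let $\ell$ be the length of $D$. The supports at the finite places give $x_{-i}\in(q/\ell)\Z$, and the support at infinity gives $|x_{-i}|\le q^{1/3}$. This is impossible.

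So all $x_{-i}$ vanish and $x_0=\pm1$. The support at $q$ forces $x_0=1$. Thus $x\in N(\Q)e_0$, that is, $\gamma\in N(\Q)H(\Q)$. It follows that
\[
\int_{[H]}P_FE=\int_{N_H(\A)\backslash H(\A)}F(g)\int_{[N_H]}E(ug,s)\psi(u)\,du\,dg .
\]
The constant term of $E$ along $U_H$ is a sum of Eisenstein series on $GL_n$, with parameters $\epsilon s$ for even $\epsilon$. They are spherical outside $q$, and the one with $\epsilon=1$ is the inducing datum. Taking Whittaker coefficients and comparing with the spectral side, we get
\[
\mathcal M_F(s)=\sum_{\epsilon\ \rm even}C_\epsilon(s)\mathcal G_F(\epsilon s),
\]
where the $C_\epsilon$ are meromorphic and independent of $D$ and $F_\infty$, and $C_1=1$.

\smallskip
\textit{The coefficients.} By \eqref{crude}, $\mathcal M_F$ is entire. By the functional equation it is invariant under even sign changes. For generic $s$ the functionals $F\mapsto\mathcal G_F(\epsilon s)$ are linearly independent. Indeed, by \eqref{cauchy}, Hecke polynomials in $g_2$ of bounded length produce the first $2^n$ powers of $\sum_i2^{-\epsilon_is_i}$, and these numbers are distinct. Comparing the coefficients of $\mathcal G_F(\epsilon s)$ in $\mathcal M_F(s)=\mathcal M_F(\epsilon s)$ gives $C_\epsilon(s)=C_1(\epsilon s)=1$.
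\end{proof}

\subsection{Proof of Theorem \ref{thm}}
Fix one archimedean test function $F_0$ as above, real on the torus, with $\hat F_0(0)\ne0$. Put
\[
w_\pi=v_q|c_\varphi|^2\hat F_0(\nu)^2\ge0,\qquad d\mu=\hat F_0^2\,d\mu_0 .
\]
The measure $\mu$ is finite, and $0$ lies in its support.

Let $h$ be as in (B). The function $\hat F_0h$ is entire, Weyl invariant and rapidly decreasing on vertical strips. So its Euclidean Fourier transform decays faster than any exponential. Cut this transform off smoothly and invariantly at radius $c\log q$, with $c$ small. This gives $\hat F_0h=h_1+h_2$, where $h_1$ is of Paley--Wiener type $c\log q$ and
\[
h_2(\nu)\ll_{A'}q^{-A'}(1+|\nu|)^{-A'}\qquad(|\Re\nu_j|\le\tfrac12)
\]
for every $A'$. By Gangolli's Paley--Wiener theorem \cite{Ga}, $h_1$ is the spherical transform of a smooth function supported in $\|g\|\le q^{1/4}$. Convolving $F_0$ with it gives a function $F_\infty$ to which Proposition \ref{exact} applies, with $\hat F_\infty=\hat F_0h_1$.

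By \eqref{Fp} and \eqref{Finf}, the resulting identity is (B) without error term, but with $\hat F_0^2h$ replaced by $\hat F_0^2h-\hat F_0h_2$. It remains to bound the contribution of $h_2$.

On the spectral side, $|D|\le q^C$, so Cauchy--Schwarz and \eqref{crude} bound it by $q^{-A}\prod(1+|s_i|)^{-A}$ for any $A$. On the geometric side, Stirling's formula bounds $|\prod_i\gamma_\nu(s_i)|^2d\mu_0/d\nu$ by $(1+|\nu|)^{C_A}\prod(1+|s_i|)^{-A}$ for $|\Re s_i|\le\frac15$. This gives the same estimate away from the hyperplanes $s_i=\pm s_j$. The sum over $\epsilon$ has no poles there, so the maximum principle extends the estimate to $|\Re s_i|\le\frac1{10}$.

This proves (B). Theorem \ref{thm} now follows from Lemma \ref{main}. \qed

\end{document}
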